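\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\Rev}{\mathrm{Rev}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\fail}{\mathrm{fail}}

\begin{document}

\title{Pricing Lotteries for Many Buyers:\\ An Approximation Scheme for Optimal Dominant-Strategy Auctions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A revenue-maximizing menu of lotteries for one buyer with explicitly listed types can be found by linear programming. When many buyers compete for a limited supply, the problem is known to remain tractable under Bayesian incentive compatibility. Under dominant strategies, the only general method known for approaching the optimal revenue takes time exponential in the number of buyers. We give a quasi-polynomial-time approximation scheme for the dominant-strategy problem. For independent unit-demand or additive buyers, whose values may be arbitrarily correlated across items, it computes and runs a $(1-\eps)$-optimal auction in time $N^{O(\log(N/\eps)/\eps)}$, where $N$ bounds the numbers of buyers, items and types per buyer. The auction is exactly truthful and always feasible. The scheme is a black-box reduction: under any downward-closed constraint, an $\alpha$-approximation algorithm for welfare yields an $\alpha-\eps$ fraction of the optimal dominant-strategy revenue. It extends to arbitrary valuations, given an algorithm for virtual welfare, and to buyers who are correlated through a hidden common state. The proof shows that some nearly optimal auction ignores a small random set of buyers, which forces its menus to be close to polynomials of low degree in the competing bids.
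\end{abstract}

\section{Introduction}
\label{sec:intro}

Randomization can make an intractable pricing problem tractable. Consider a seller facing one unit-demand buyer whose valuation is drawn from an explicit list. Finding the best item prices is APX-hard~\cite{GHKKKM}, and much stronger hardness results are known~\cite{Briest}. Briest, Chawla, Kleinberg and Weinberg~\cite{BCKW} observed that the best menu of \emph{lotteries} is the solution of a small linear program, and proved that it can earn unboundedly more than item prices. They offered this as a test case for a general question: does randomizing the allocation remove the computational obstacles to revenue maximization?

The central case of that question is an auction, in which many buyers compete for the same items. Here the answer may depend on the notion of truthfulness. Under \emph{Bayesian} incentive compatibility, a buyer must prefer the truth on average over her rivals' types. She then faces a single averaged menu, so the linear program has polynomially many variables, and Cai, Daskalakis and Weinberg~\cite{CDW12a,CDW12b,CDW13a,CDW13b} showed how to solve it given an algorithm for welfare maximization. Under \emph{dominant strategies}, she must prefer the truth whatever her rivals report. This is the guarantee that Myerson's single-item auction provides~\cite{Mye}, and it does not require buyers to share a prior or to trust one another's rationality. But now there is a separate menu for every buyer and every profile of competing bids. With $n$ buyers and $k$ types each, the linear program has more than $k^n$ variables~\cite{CS,DFK}. The Bayesian solution is no substitute, because the two optimal revenues differ already for two items~\cite{Yao17}. To our knowledge it was not known whether nearly optimal dominant-strategy auctions even have descriptions of size subexponential in $n$.

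An example shows why they do. Suppose that an auction offers buyer $1$ one of two menus, according to the parity of the number of her rivals who have a high type, and that each rival is high independently with probability $1/2$. This rule depends on every bid, and no polynomial of low degree approximates it. Now send each buyer away with a small probability $\delta$, replace her bid by a fresh sample from her distribution, and run the same auction. The remaining buyers still want to bid truthfully. The auction still sees correctly distributed bids, so only a $\delta$ fraction of the revenue is lost. Yet the parity of the new bids agrees with that of the old ones with probability just $(1+(1-\delta)^{n-1})/2$. Up to an exponentially small error, buyer $1$ now faces the average of the two menus, whatever her rivals say. We will see that the same operation removes the high-degree part of every auction. It needs lotteries, since only for lotteries is an average of menus again a menu.

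\paragraph{Our contributions.}
We address two questions.
\begin{enumerate}
\item Can a nearly optimal dominant-strategy auction for many buyers be described, computed and run without enumerating the profiles of bids?
\item Does dominant-strategy revenue maximization reduce to welfare maximization, as its Bayesian counterpart does?
\end{enumerate}
We answer both affirmatively, in quasi-polynomial time. In the \emph{independent model}, the buyers' types are independent and each is drawn from an explicit list. Given an $\alpha$-approximation algorithm for welfare under a downward-closed constraint, we obtain an $\alpha-\eps$ fraction of the optimal dominant-strategy revenue in time $N^{O(\log(N/\eps)/\eps)}$ (Theorem~\ref{t:indep}). For unit-demand or additive buyers we have $\alpha=1$, so this is an approximation scheme. In the \emph{hidden-state model}, the types are independent only conditionally on an unobserved state, such as a common shock to demand. There we obtain the same guarantee in time $N^{O(\log^2(N/\eps)/\eps^4)}$, where $N$ also bounds the number of states (Theorem~\ref{t:hidden}). Both results extend to arbitrary valuations and to the welfare objective (Section~\ref{sec:ext}).

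The guarantees are multiplicative. We make no assumption on the range of the values, the sizes of the probabilities, or the correlation between one buyer's values for different items. Truthfulness is exact and holds at every profile. As in~\cite{BCKW}, buyers are risk neutral and evaluate a lottery by its expectation. Deterministic auctions admit no comparable scheme, even for one buyer, unless NP has quasi-polynomial-time algorithms~\cite{GHKKKM}. Our running time is not polynomial, and we do not claim that its exponent is optimal.

The main difficulty lies in passing from an approximation of an auction to an auction. Menus predicted by polynomials occasionally promise the same item to two buyers. Cancelling the sale when this happens destroys truthfulness, because a buyer can cause or avoid the cancellation by changing her bid. We instead serve a buyer only if \emph{none} of her possible bids would lead to a conflict, a condition that she cannot influence. This is affordable only when conflicts have inverse-polynomial probability, including at profiles that contain a very unlikely type. Logarithmic degree gives exactly that accuracy. We find suitable polynomials by stochastic gradient steps, each of which solves one single-buyer pricing program per buyer and calls the welfare algorithm polynomially many times.

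\paragraph{Related work.}
The closest results are the following. Conitzer and Sandholm~\cite{CS} and Dobzinski, Fu and Kleinberg~\cite{DFK} compute optimal randomized dominant-strategy auctions in time polynomial in the size of the joint distribution, which is exponential for independent buyers. Daskalakis and Weinberg~\cite{DW} use symmetry to handle identically distributed buyers and a constant number of items. Optimal auctions are also known for i.i.d.\ two-point values~\cite{Yao17,LLW}. For heterogeneous buyers, dominant-strategy auctions are known to achieve constant factors in several settings~\cite{CHMS,Alaei,Yao15}. The reductions of~\cite{CDW12b,CDW13a,CDW13b} use the same input model as our independent model and run in polynomial time, but they produce Bayesian mechanisms; see also~\cite{COVZ}. The quasi-polynomial scheme of Kothari et al.~\cite{KMSSW} concerns a different source of exponential size, namely one buyer with independent values for many items. The known barriers to black-box reductions~\cite{CIL,GLT} concern other guarantees: worst-case performance of the mechanism, or an algorithm that is good only on average.

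Learned auctions~\cite{DFNPR} are a practical approach to our problem. In particular, GemNet~\cite{WJP} predicts each buyer's menu from the competing bids and then repairs conflicts between menus. Our auction has the same overall form, with a different repair and a guarantee on revenue and running time.

We borrow several techniques. Setting aside a random group of buyers goes back to random-sampling auctions~\cite{GHW}. Deriving low-degree approximations from noise stability is a standard method in learning theory~\cite{LMN,KOS,BOW}. Decomposing fractional allocations with an approximation algorithm is due to Carr and Vempala~\cite{CV} and was brought to mechanism design by Lavi and Swamy~\cite{LS}; our version uses Blackwell's approachability argument~\cite{Bla}. The optimization is online gradient ascent~\cite{Zin}. Section~\ref{sec:hidden} combines the conditioning idea of correlation rounding~\cite{RT} with the usual analysis of mixture forecasters~\cite{CBL}.

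\section{Preliminaries}
\label{sec:prelim}

There are $n$ buyers. An \emph{allocation} is a vector $y=(y_1,\ldots,y_n)$ with $y_i\in\R^{m_i}$ and $m_i\le m$, and we write $\ell=\sum_i m_i$. Buyer $i$ has a list $T_i$ of at most $k$ types. A type is a vector $t\in\R_+^{m_i}$, whose value for $y$ is $t\cdot y_i$. The feasible allocations form a finite set $\F$. Its convex hull $P$ is the set of expectations of lotteries over feasible allocations. We assume the following.
\begin{itemize}
\item[(F1)] Buyers can be excluded: replacing any block $y_i$ of $y\in\F$ by $0$ gives a member of $\F$.
\item[(F2)] $\F$ contains the $\ell$ unit vectors, $\F\subseteq[-H,H]^\ell$ for a given integer $H\ge1$, and $t\cdot y_i\ge0$ for all $y\in\F$ and $t\in T_i$.
\item[(F3)] A deterministic oracle, given a rational $w\in\R^\ell$, returns $y\in\F$ with $w\cdot y\ge\alpha\max_{y'\in P}w\cdot y'$. Here $\alpha\in(0,1]$.
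\end{itemize}

In the main example, $y_{ij}\in\{0,1\}$ indicates that buyer $i$ receives item $j$, the family $\F$ is downward closed, and $H=1$. Pairs $(i,j)$ that are never feasible are deleted. An $\alpha$-approximation algorithm for non-negative weights then gives (F3): run it on the positive part of $w$ and discard the pairs of negative weight. For unit-demand buyers $\F$ is the set of matchings, and for additive buyers it is the set of all assignments of the items. In both cases (F3) holds with $\alpha=1$ in polynomial time. We allow negative coordinates and $H>1$ only for the sake of Section~\ref{sec:ext}.

A \emph{menu} for buyer $i$ is a list $(x(t),p(t))_{t\in T_i}$ with $x(t)\in[-H,H]^{m_i}$ that satisfies
\begin{equation}
\label{e:menu}
0\le p(t)\le t\cdot x(t),\qquad t\cdot x(t)-p(t)\ge t\cdot x(t')-p(t')\qquad\text{for all }t,t'\in T_i .
\end{equation}
These are the incentive constraints of the linear program in~\cite{BCKW}. The menus form a polytope $K_i$. An \emph{auction} maps each profile $v\in\prod_iT_i$ to an expected allocation $x(v)\in P$ and expected payments $p_i(v)$. It is \emph{truthful} if $(x_i(t,v_{-i}),p_i(t,v_{-i}))_{t\in T_i}\in K_i$ for all $i$ and $v_{-i}$.

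This is dominant-strategy incentive compatibility with individual rationality. Requiring non-negative payments loses nothing: if the lowest price in a menu is negative, raise all its prices equally until the lowest is zero. Individual rationality can be made to hold for every outcome of the lottery by charging in proportion to the realized reported value, as in~\cite{DW}. Truthfulness also extends to valuations outside the lists.\footnote{If exactly one buyer reports a valuation outside her list, give her the entry of her menu that is best for that valuation, or nothing if she prefers, and exclude all others. If several do so, exclude everyone. Each buyer still chooses from a set of options that does not depend on her report.} For a prior $f$ on profiles, $\Rev(\A)$ is the expected total payment in auction $\A$, and $\OPT$ is its maximum over all truthful auctions.

\paragraph{The Independent Model.}
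The prior is $f=\prod_if_i$, and each $f_i$ is given as a list of probabilities on $T_i$.

\paragraph{The Hidden-State Model.}
The prior is $f=\sum_{s=1}^S\pi_sf^s$, where $\pi$ is a distribution on states and each $f^s=\prod_if_i^s$ is a product distribution. The input lists $\pi$ and all $f_i^s$. The auction does not observe the state. The case $S=1$ is the independent model, and every prior with $S$ support points is also of this form.

\medskip
We put $N=n+m+k+S+H$ and let $b$ bound the bit length of the numbers in the input and in $\F$. An oracle call, or a sample from an explicit rational distribution, counts as one step. We assume that $1/\eps$ is an integer and set $\kappa=\eps/9$. For a distribution $\nu$ on profiles and a set $C$ of buyers, $\nu(v_C)$ denotes a marginal probability. Finally, let
\begin{equation}
\label{e:R}
R=\max_{i,s}\ \max_{(x,p)\in K_i}\ \pi_s\sum_{t\in T_i}f_i^s(t)\,p(t),
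\end{equation}
which can be computed by linear programming. If $R=0$ then $\OPT=0$. Otherwise we rescale the values so that $R=1$.

\begin{fact}
\label{f:scale}
$\OPT\ge1/(2Hm)$.
\end{fact}
\begin{proof}
Take $i$, $s$ and $(x,p)$ attaining (\ref{e:R}). Exclude all other buyers, and offer buyer $i$ the allocations $(x(t)+H\one)/(2Hm)$ at prices $p(t)/(2Hm)$. This is a menu. Its allocations are non-negative with coordinate sum at most $1$, so they are feasible by (F1) and (F2). Payments are non-negative, and state $s$ alone contributes $1/(2Hm)$.
\end{proof}

\section{The Independent Model}
\label{sec:indep}

This section proves our first main result. Sections~\ref{sec:degree} and~\ref{sec:algo} are written for an arbitrary number $S$ of states, because we will reuse them. On a first reading one may take $S=1$.

\begin{theorem}
\label{t:indep}
In the independent model, there is a randomized algorithm that runs in time
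$N^{O(\log(N/\eps)/\eps)}\poly(b)$
and outputs an auction that can be executed within the same time bound. The auction is truthful and feasible for every outcome of the algorithm's coin flips. In expectation over these coin flips, its revenue is at least $(\alpha-\eps)\OPT$.
\end{theorem}

\subsection{Ignoring a Few Buyers}
\label{sec:ignore}

Call an auction \emph{$\delta$-oblivious} if it is the average of truthful auctions $\A_\xi$ over a random index $\xi$, where $\A_\xi$ does not depend on the reports of a set $D_\xi$ of buyers, and the random set $D_\xi$ contains each buyer independently with probability $\delta$. Such an auction is itself truthful, since $P$ and the $K_i$ are convex.

\begin{lemma}
\label{l:ignore}
In the independent model, some $\delta$-oblivious auction has revenue $(1-\delta)\OPT$.
\end{lemma}
\begin{proof}
For a set $D$, let $\A_D$ replace the report of each $i\in D$ by a fresh sample from $f_i$, run an optimal auction, and then exclude the buyers in $D$ and charge them nothing. This is feasible by (F1). A buyer outside $D$ faces an average of menus of the optimal auction, with weights that do not depend on her report, so $\A_D$ is truthful. The profile given to the optimal auction has distribution $f$. Hence each buyer outside $D$ makes the same expected payment as in the optimal auction. Now average over a random $D$.
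\end{proof}

\subsection{Menus of Low Degree}
\label{sec:degree}

Our approximations must be accurate even when one buyer reports a type of tiny or zero probability. We therefore measure them under a flattened prior. Let
\[
\mu_i^s(t)=\Bigl(1-\frac1{2n}\Bigr)f_i^s(t)+\frac1{2n|T_i|},\qquad \mu^s=\prod_i\mu_i^s,\qquad \mu=\frac1S\sum_s\mu^s .
\]
Since $(1-1/(2n))^n\ge1/2$ and $\mu_i^s(t)\ge1/(2nk)$, we have
\begin{equation}
\label{e:mu}
f^s(v_{-i})\le2\mu^s(v_{-i})\qquad\text{and}\qquad \mu(t,v_{-i})\ge\frac{\mu(v_{-i})}{2nk}\quad\text{for all }t\in T_i .
\end{equation}

Fix a degree $d$ and a buyer $i$. For a state $s$, a set $A\subseteq[n]\setminus\{i\}$ with $|A|\le d$, and a partial profile $z\in\prod_{j\in A}T_j$, define the \emph{feature}
\[
\varphi_{s,A,z}(v_{-i})=\frac{\mu^s(v_{-i})}{S\mu(v_{-i})}\cdot\one[v_A=z]\ \in[0,1].
\]
There are at most $S(nk)^d$ features. When $S=1$ the first factor equals $1$, and the features span the polynomials of degree $d$ in the indicators of the competing bids.

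\begin{lemma}
\label{l:degree}
Let $g=\E_\xi\, g_\xi$, where each $g_\xi$ is a function of $v_{-i}$ with values in $[-H,H]$ that does not depend on the coordinates in $D_\xi$, and $D_\xi$ contains each buyer independently with probability $\delta$. Then some linear combination $\tilde g$ of the features, with coefficients in $[-2^dH,2^dH]$, satisfies $\E_\mu|g-\tilde g|\le He^{-\delta d/2}$.
\end{lemma}
\begin{proof}
Fix $s$, and take conditional expectations and $L_2$ norms under the product measure $\mu^s$. We use the Efron--Stein decomposition~\cite[Section~8.3]{OD}. Every function $g$ is the sum of the mutually orthogonal functions
\[
g^A=\sum_{C\subseteq A}(-1)^{|A\setminus C|}\,\E[g\mid v_C],\qquad A\subseteq[n]\setminus\{i\}.
\]
The formula shows that $g^A$ is linear in $g$, depends only on $v_A$, and is bounded by $2^{|A|}H$ in absolute value. It also shows that $g_\xi^A=0$ whenever $A$ meets $D_\xi$. By the Cauchy--Schwarz inequality over $\xi$,
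\[
\|g^A\|^2=\bigl\|\E_\xi\bigl[\one[A\cap D_\xi=\emptyset]\,g_\xi^A\bigr]\bigr\|^2\le(1-\delta)^{|A|}\,\E_\xi\|g_\xi^A\|^2 .
\]
Put $g_s=\sum_{|A|\le d}g^A$. Since $\sum_A\|g_\xi^A\|^2=\|g_\xi\|^2\le H^2$, summing over $|A|>d$ gives $\|g-g_s\|^2\le e^{-\delta d}H^2$.

Now let $\tilde g=\sum_s\frac{\mu^s}{S\mu}\,g_s$. This is a combination of features in which $\varphi_{s,A,z}$ has the coefficient $g^A(z)$, computed under $\mu^s$. The weights $\mu^s/(S\mu)$ sum to $1$ at every point, so
\[
\E_\mu|g-\tilde g|\le\frac1S\sum_s\E_{\mu^s}|g-g_s|\le He^{-\delta d/2}.\qedhere
\]
\end{proof}

A \emph{parameter vector} $\theta$ has one coefficient for each buyer $i$, type $t\in T_i$, coordinate $j\le m_i$ and feature. Its dimension $L$ is at most $nkmS(nk)^d$. Taking the corresponding combinations of features gives each buyer a table $a_i^\theta(v_{-i})\in\R^{T_i\times m_i}$, which we call her \emph{target}. Row $t$ of the target predicts the allocation that she should receive on reporting $t$. Targets are linear in $\theta$.

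\subsection{A Quasi-Polynomial-Time Algorithm}
\label{sec:algo}

We now show how to compete with every oblivious auction.

\begin{theorem}
\label{t:compete}
In either model, given $\delta\in(0,1)$, a randomized algorithm running in time $N^{O(\log(N/\eps)/\delta)}\poly(b)$ outputs an auction that can be executed within the same time bound and is always truthful and feasible. For every $\delta$-oblivious auction $\hat\A$, the expected revenue of the output is at least
\[
(1-2\kappa)\,\alpha\,\Rev(\hat\A)-3\kappa\,\OPT .
\]
\end{theorem}

Theorem~\ref{t:indep} follows by taking $\delta=\kappa$ and applying Lemma~\ref{l:ignore}.

The algorithm uses the oracle only through the following test, whose proof is in Appendix~\ref{a:test}. Let $c\in\R^\ell$ have all coordinates equal to $1/(\ell+1)$, and define
\[
\beta=(1-2\kappa)\alpha,\qquad P'=\beta P+2\kappa c,\qquad \rho=\frac{\kappa}{\ell+1}.
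\]

\begin{lemma}
\label{l:test}
There is a deterministic procedure that takes a rational $x\in[-H,H]^\ell$, runs in time polynomial in $N$, $1/\kappa$, $b$ and the bit length of $x$, and does one of two things. It either \emph{accepts} and returns a distribution on $\F$ with mean exactly $x$, or \emph{rejects} and returns $w$ with $\|w\|_\infty\le1$ such that $w\cdot(x-y)\ge\rho$ for all $y\in P'$.
\end{lemma}

To express revenue as an expectation under $\mu$, define for a menu $(x,p)\in K_i$
\[
r_i(p;v_{-i})=\frac1{\mu(v_{-i})}\sum_{t\in T_i}f(t,v_{-i})\,p(t).
\]
The revenue of any truthful auction is $\E_{v\sim\mu}\sum_ir_i(p_i(\cdot,v_{-i});v_{-i})$. By $R=1$ and (\ref{e:mu}), the sum in this definition is at most $\sum_sf^s(v_{-i})\le2S\mu(v_{-i})$. Therefore
\begin{equation}
\label{e:rbound}
0\le r_i(p;v_{-i})\le2S .
\end{equation}

Set $\Lambda=4n^2kS/\rho$. Each parameter vector $\theta$ defines an auction $\A(\theta)$ as follows.
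\begin{itemize}
\item[(1)] The \emph{tentative menu} $(x_i,p_i)$ of buyer $i$ at $v_{-i}$ is an optimal solution, found by a fixed deterministic algorithm, of the linear program
\begin{equation}
\label{e:lp}
\max_{(x,p)\in K_i}\ r_i(p;v_{-i})-\Lambda\,\|x-a_i^\theta(v_{-i})\|_1 .
\end{equation}
The \emph{tentative allocation} at a profile $v$ gives each buyer $i$ the entry $x_i(v_i)$ of her tentative menu at $v_{-i}$. Let $\fail(v)=1$ if Lemma~\ref{l:test} rejects this allocation, and $\fail(v)=0$ otherwise.
\item[(2)] On reports $v$, buyer $i$ is \emph{served} if $\fail(t,v_{-i})=0$ for every $t\in T_i$.
\item[(3)] If some buyer is served, then $\fail(v)=0$. In that case, sample from the distribution that the test returns at $v$, exclude the buyers who are not served, and charge each served buyer $p_i(v_i)$. Otherwise exclude everyone.
\end{itemize}

\begin{lemma}
\label{l:repair}
For every $\theta$, the auction $\A(\theta)$ is truthful and feasible. With $p_i$ denoting the tentative prices at $v_{-i}$,
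\[
\Rev(\A(\theta))\ge\E_{v\sim\mu}\Bigl[\sum_ir_i(p_i;v_{-i})-\Lambda\rho\,\fail(v)\Bigr].
\]
\end{lemma}
\begin{proof}
Feasibility follows from (F1). Both the tentative menu of buyer $i$ and the decision to serve her depend only on $v_{-i}$. If she is served, she faces exactly her tentative menu, because the test returns a distribution with the exact mean. If not, she faces the zero menu. This proves truthfulness.

By a union bound and (\ref{e:mu}), the probability under $\mu$ that $i$ is not served is at most
\[
\sum_{v_{-i}}\sum_{t\in T_i}\mu(v_{-i})\,\fail(t,v_{-i})\le2nk\,\E_\mu[\fail].
\]
By (\ref{e:rbound}), the revenue lost from all unserved buyers is at most $n\cdot2S\cdot2nk\,\E_\mu[\fail]=\Lambda\rho\,\E_\mu[\fail]$.
\end{proof}

It remains to find a good $\theta$. We will move it in directions supplied by the test and by the dual of (\ref{e:lp}). Write $a_i$ for the target. The objective in (\ref{e:lp}) is the minimum of $r_i(p;v_{-i})-g\cdot(x-a_i)$ over tables $g$ with $\|g\|_\infty\le\Lambda$. Exchanging the maximum and the minimum by linear programming duality, we can compute a table $g_i$ with $\|g_i\|_\infty\le\Lambda$ such that
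\begin{equation}
\label{e:dual}
r_i(\bar p;v_{-i})-g_i\cdot(\bar x-a_i)\ \le\ r_i(p_i;v_{-i})-\Lambda\|x_i-a_i\|_1\qquad\text{for all }(\bar x,\bar p)\in K_i .
\end{equation}
Choose the parameters
\[
\sigma=\frac{\kappa}{2Hm},\quad d=\Bigl\lceil\frac2\delta\ln\frac{2\Lambda nkmH}{\sigma}\Bigr\rceil,\quad W=2^dH,\quad I=\Bigl\lceil\frac{2LW\Lambda}{\sigma}\Bigr\rceil^2,\quad\eta=\frac{W}{2\Lambda\sqrt I}.
\]
The algorithm starts from $\theta^1=0$ and performs the following steps for $\tau=1,\ldots,I$.
\begin{itemize}
\item[(a)] Draw a fresh $v\sim\mu$. For each $i$, compute the target $a_i=a_i^{\theta^\tau}(v_{-i})$, the tentative menu $(x_i,p_i)$ and the table $g_i$.
\item[(b)] Test the tentative allocation at $v$. Let $w$ be the returned vector if the test rejects, and $w=0$ otherwise. Obtain $h_i$ from $g_i$ by subtracting $\Lambda w_i$ from row $v_i$.
\item[(c)] Let $\nabla^\tau$ be the gradient of the linear function $\theta\mapsto\sum_ih_i\cdot a_i^\theta(v_{-i})$. Round each coordinate toward zero to a multiple of $\sigma/(2LW)$, obtaining $\tilde\nabla^\tau$. Let $\theta^{\tau+1}$ be $\theta^\tau+\eta\tilde\nabla^\tau$ with each coordinate clipped to $[-W,W]$.
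\end{itemize}
It outputs $\A(\theta^\tau)$ for a uniformly random $\tau\in[I]$.

\begin{proof}[Proof of Theorem~\ref{t:compete}]
Truthfulness and feasibility are given by Lemma~\ref{l:repair}. We have $d=O(\log(N/\eps)/\delta)$, so $L$, $W$, $I$ and $1/\kappa$ are all $N^{O(d)}$. Every coordinate of every $\theta^\tau$ is an integer combination of $W$ and $\eta\sigma/(2LW)$ lying in $[-W,W]$, so bit lengths do not grow from one iteration to the next. An iteration computes $n$ menus and performs one test. An execution of $\A(\theta)$ does the same at no more than $nk$ profiles. This proves the time bounds.

Let $\hat\A=(\hat x,\hat p)$ be $\delta$-oblivious. We compare the algorithm with
\[
\bar x=\beta\hat x+2\kappa c,\qquad\bar p=\beta\hat p .
\]
Then $\bar x(v)\in P'$ for every $v$. For each $v_{-i}$, the table $\bar x_i=\bar x_i(\cdot,v_{-i})$ and the prices $\bar p_i=\bar p_i(\cdot,v_{-i})$ form a menu. Indeed, scaling a menu and adding the same non-negative vector to all its allocations preserves (\ref{e:menu}), and $\beta H+2\kappa\le H$. Each entry of $\bar x_i$, as a function of $v_{-i}$, satisfies the hypothesis of Lemma~\ref{l:degree}. There are at most $nkm$ entries in total, so by the choice of $d$ there is $\theta^*\in[-W,W]^L$ with
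\begin{equation}
\label{e:approx}
2\Lambda\,\E_{v\sim\mu}\sum_i\|a_i^{\theta^*}(v_{-i})-\bar x_i\|_1\le2\Lambda\,nkm\,He^{-\delta d/2}\le\sigma .
\end{equation}

Consider one iteration $\tau$, with sample $v$, and let $\Delta=\sum_i\|x_i-a_i\|_1$. Summing (\ref{e:dual}) over the buyers gives
\[
\sum_ig_i\cdot(\bar x_i-a_i)\ge\sum_i\bigl(r_i(\bar p_i;v_{-i})-r_i(p_i;v_{-i})\bigr)+\Lambda\Delta .
\]
Since $\bar x(v)\in P'$, Lemma~\ref{l:test} gives $\sum_iw_i\cdot(x_i(v_i)-\bar x_i(v_i))\ge\rho\,\fail(v)$. This also holds when the test accepts, as then both sides are zero. Using $\|w\|_\infty\le1$ we obtain
\[
\sum_iw_i\cdot\bigl(a_i(v_i)-\bar x_i(v_i)\bigr)\ge\rho\,\fail(v)-\Delta .
\]
Multiply this inequality by $\Lambda$ and add it to the previous display. The terms $\Lambda\Delta$ cancel, leaving
\begin{equation}
\label{e:step}
\sum_ih_i\cdot(\bar x_i-a_i)\ \ge\ \sum_ir_i(\bar p_i;v_{-i})-\Bigl[\sum_ir_i(p_i;v_{-i})-\Lambda\rho\,\fail(v)\Bigr].
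\end{equation}
The sample $v$ is independent of $\theta^\tau$. Conditionally on $\theta^\tau$, the first sum on the right has expectation $\beta\Rev(\hat\A)$, and by Lemma~\ref{l:repair} the bracket has expectation at most $\Rev(\A(\theta^\tau))$. Moreover, $\nabla^\tau\cdot(\theta^*-\theta^\tau)=\sum_ih_i\cdot(a_i^{\theta^*}(v_{-i})-a_i)$ and $\|h_i\|_\infty\le2\Lambda$. Hence (\ref{e:approx}) and (\ref{e:step}) imply
\begin{equation}
\label{e:progress}
\E\bigl[\nabla^\tau\cdot(\theta^*-\theta^\tau)\bigr]\ge\beta\Rev(\hat\A)-\E\bigl[\Rev(\A(\theta^\tau))\bigr]-\sigma .
\end{equation}

Finally we bound the left side on average. Features lie in $[0,1]$, so $\|\tilde\nabla^\tau\|_2^2\le4\Lambda^2L$. Clipping does not increase the distance to $\theta^*$, and therefore
\[
\|\theta^{\tau+1}-\theta^*\|_2^2\le\|\theta^\tau-\theta^*\|_2^2-2\eta\,\tilde\nabla^\tau\cdot(\theta^*-\theta^\tau)+4\eta^2\Lambda^2L .
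\]
Summing over $\tau$ and using $\|\theta^*\|_2^2\le LW^2$ yields
\[
\frac1I\sum_{\tau}\tilde\nabla^\tau\cdot(\theta^*-\theta^\tau)\le\frac{LW^2}{2\eta I}+2\eta\Lambda^2L=\frac{2LW\Lambda}{\sqrt I}\le\sigma .
\]
Replacing $\tilde\nabla^\tau$ by $\nabla^\tau$ changes each term by at most $L\cdot\frac{\sigma}{2LW}\cdot2W=\sigma$. Averaging (\ref{e:progress}) over $\tau$ now shows that the expected revenue of the output is at least $\beta\Rev(\hat\A)-3\sigma$. By Fact~\ref{f:scale}, $\sigma\le\kappa\,\OPT$.
\end{proof}

\section{The Hidden-State Model}
\label{sec:hidden}

With correlated buyers, the proof of Lemma~\ref{l:ignore} breaks down. Independent replacement bids have the wrong joint distribution, and the optimal auction may earn nothing on them. Drawing the replacements conditionally on all remaining bids would restore the distribution, but it would let a buyer influence her own menu. We resolve this by excluding a second group of buyers and conditioning on their bids alone.

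\begin{theorem}
\label{t:hidden}
In the hidden-state model, the conclusion of Theorem~\ref{t:indep} holds with the time bound $N^{O(\log^2(N/\eps)/\eps^4)}\poly(b)$.
\end{theorem}

Since $(1-2\kappa)(1-4\kappa)\alpha-3\kappa\ge\alpha-\eps$, this follows from Theorem~\ref{t:compete} and the next lemma.

\begin{lemma}
\label{l:hidden}
Let $\zeta=\kappa/(2HmnS)$, $J=\lceil9\kappa^{-3}\ln(S/\zeta)\rceil$ and $\delta=\kappa/J$. In the hidden-state model, some $\delta$-oblivious auction has revenue at least $(1-4\kappa)\OPT$.
\end{lemma}

The auction is defined as follows. Let $q=\frac1S\sum_sf^s$ be the mixture with uniform weights.
\begin{itemize}
\item[(1)] Independently for each buyer, place her in block $D_j$ with probability $\delta$ for each $j\in[J]$, and in no block with the remaining probability $1-\kappa$. Write $B_j=D_1\cup\cdots\cup D_{j-1}$ and $U=D_1\cup\cdots\cup D_J$.
\item[(2)] Choose $j\in[J]$ uniformly. Replace the reports of $D_j$ by a sample from the conditional distribution of $q$ given the reports $v_{B_j}$. If $q(v_{B_j})=0$, use a fixed arbitrary replacement.
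\item[(3)] Run an optimal auction $(x^*,p^*)$ on the resulting profile. Exclude all buyers in $U$ and charge them nothing.
\end{itemize}
The idea is that $q$ can predict only a few blocks badly, because its total log-likelihood is within $\ln S$ of that of the true state. We need this with high probability and not merely on average, since much of the revenue may come from rare profiles.

\begin{proof}[Proof of Lemma~\ref{l:hidden}]
Fix the blocks and $j$. The replacement bids depend only on the reports of excluded buyers. Thus a buyer outside $U$ faces an average of menus with weights that do not depend on her report, and the auction is truthful. It ignores the reports of $D_j$, and $D_j$ contains each buyer independently with probability $\delta$. So the average over the blocks and $j$ is $\delta$-oblivious.

To bound the revenue, fix the blocks. For a state $s$ and a profile $u$ in the support of $f^s$, define
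\[
\lambda_j^s(u)=\frac{q(u_{D_j}\mid u_{B_j})}{f^s(u_{D_j})}>0 .
\]
Given $j$, the optimal auction is run on $u$ with probability $\sum_s\pi_sf^s(u_{[n]\setminus D_j})\,q(u_{D_j}\mid u_{B_j})$. When $f^s(u)>0$, the term for $s$ equals $\pi_sf^s(u)\lambda_j^s(u)$. Payments are non-negative, so the revenue, averaged over $j$, is at least
\begin{equation}
\label{e:hiddenrev}
\sum_s\pi_s\,\E_{u\sim f^s}\Bigl[\Bigl(\frac1J\sum_j\lambda_j^s(u)\Bigr)\sum_{i\notin U}p_i^*(u)\Bigr].
\end{equation}

Fix $s$, let $u\sim f^s$, and abbreviate $\lambda_j=\lambda_j^s(u)$. The blocks are independent under $f^s$, so $\E[\lambda_j\mid u_{B_j}]\le1$. As $\lambda_1,\ldots,\lambda_{j-1}$ are determined by $u_{B_j}$, it follows that $\E\prod_j\frac{1+\lambda_j}2\le1$. Let $E_s$ be the event that this product exceeds $1/\zeta$. It has probability at most $\zeta$ and depends only on $u_U$. By the chain rule, $\prod_j\lambda_j=q(u_U)/f^s(u_U)\ge1/S$. Outside $E_s$ we therefore have
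\[
\prod_j\Bigl(1+\frac{(1-\sqrt{\lambda_j})^2}{2\sqrt{\lambda_j}}\Bigr)=\prod_j\frac{1+\lambda_j}{2\sqrt{\lambda_j}}\le\frac{\sqrt S}{\zeta}.
\]
Every factor is at least $1$, and a factor with $\lambda_j<1-\kappa$ is at least $1+\kappa^2/8\ge e^{\kappa^2/9}$. So at most $9\kappa^{-2}\ln(S/\zeta)\le\kappa J$ indices have $\lambda_j<1-\kappa$. Hence $\frac1J\sum_j\lambda_j\ge(1-\kappa)^2$ outside $E_s$.

For $i\notin U$, the event $E_s$ is determined by $u_{-i}$. Conditioning on $u_{-i}$ and using $R=1$ gives $\pi_s\,\E_{f^s}[p_i^*\one_{E_s}]\le\zeta$. Thus (\ref{e:hiddenrev}) is at least
\[
(1-\kappa)^2\Bigl(\sum_{i\notin U}\E_f[p_i^*]-nS\zeta\Bigr).
\]
Each buyer lies outside $U$ with probability $1-\kappa$, and $nS\zeta\le\kappa\,\OPT$ by Fact~\ref{f:scale}. Averaging over the blocks gives revenue at least $(1-\kappa)^2(1-2\kappa)\OPT\ge(1-4\kappa)\OPT$.
\end{proof}

\section{Other Valuations and Objectives}
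\label{sec:ext}

Linearity of the values is only a choice of coordinates. Let $\Omega$ be a finite set of outcomes, and let each type be a non-negative function on $\Omega$ whose values are $b$-bit rationals that we can query. Assume that buyers can be excluded: from an outcome and a buyer $i$, we can compute an outcome that is worth $0$ to all types of $i$ and has unchanged values for all types of the other buyers. Combinatorial auctions have this property. As in~\cite{CDW13b}, a \emph{virtual welfare} problem asks to maximize $\sum_i\sum_{t\in T_i}w_{it}\,t(\omega)$ over $\omega\in\Omega$, for given weights $w_{it}$ of arbitrary sign. The following theorem is proved in Appendix~\ref{a:general}.

\begin{theorem}
\label{t:general}
Given $\alpha$ and a deterministic $\alpha$-approximation oracle for virtual welfare, Theorems~\ref{t:indep} and~\ref{t:hidden} hold for arbitrary valuations, with $m=k$ and $H=\lceil2/\alpha\rceil$.
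\end{theorem}

The method also turns approximation algorithms for welfare into truthful auctions, with almost no loss on average over the prior.

\begin{corollary}
\label{c:welfare}
Theorems~\ref{t:indep}, \ref{t:hidden} and~\ref{t:general} remain true when revenue is replaced by welfare and $\OPT$ by the expected maximum welfare of a feasible allocation.
\end{corollary}
\begin{proof}
Credit the seller with $t\cdot x(t)$ instead of $p(t)$ for the menu entry of type $t$, in (\ref{e:R}), in $r_i$ and in (\ref{e:hiddenrev}). The proofs use only that this credit is linear in the menu, is non-negative on $K_i$, and does not decrease when a non-negative vector is added to all allocations. The last property is used in Fact~\ref{f:scale} and in passing from $\hat\A$ to $(\bar x,\bar p)$. All three hold for the new credit. The VCG auction is truthful and maximizes welfare, so the best truthful auction attains the stated benchmark.
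\end{proof}

\appendix

\section{Testing Feasibility}
\label{a:test}

\begin{proof}[Proof of Lemma~\ref{l:test}]
Let $\Sigma$ be the simplex whose vertices are $0$ and the $\ell$ unit vectors. Its vertices lie in $\F$ by (F1) and (F2), and its barycenter is $c$. If $\|e\|_1\le1/(\ell+1)$ then $c+e\in\Sigma$, because the coordinates of $c+e$ are non-negative and sum to at most $1$.

Put $z=(x-\kappa c)/(1-\kappa)$, so that $\|z\|_\infty\le2H$, and let $Q=\lceil3H\ell(\ell+1)/\kappa\rceil^2$. Starting from $e^0=0$, do the following for $\tau=0,\ldots,Q-1$.
\begin{itemize}
\item[(1)] Call the oracle with weights $e^\tau$. Let $y^\tau$ maximize $e^\tau\cdot y$ among its answer and the vertices of $\Sigma$, breaking ties by a fixed rule.
\item[(2)] If $e^\tau\cdot(z-y^\tau)>0$, reject and return $w=e^\tau/\|e^\tau\|_\infty$. Otherwise set $e^{\tau+1}=e^\tau+z-y^\tau$.
\end{itemize}
If no step rejects, accept. The running time is as claimed.

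Suppose that the procedure accepts. Each step gives $\|e^{\tau+1}\|_2^2\le\|e^\tau\|_2^2+9H^2\ell$. Hence $\|e^Q\|_1\le3H\ell\sqrt Q\le\kappa Q/(\ell+1)$. Since $e^Q=Qz-\sum_\tau y^\tau$,
\[
x=(1-\kappa)\cdot\frac1Q\sum_\tau y^\tau+\kappa\Bigl(c+\frac{1-\kappa}{\kappa Q}\,e^Q\Bigr).
\]
The point in parentheses lies in $\Sigma$. This is an explicit convex combination of members of $\F$, and we return it.

Suppose that step $\tau$ rejects. Then $w\cdot x>(1-\kappa)\,w\cdot y^\tau+\kappa\,w\cdot c$. By (F3), every $y\in P'$ satisfies $w\cdot y\le(1-2\kappa)\,w\cdot y^\tau+2\kappa\,w\cdot c$. Therefore
\[
w\cdot(x-y)>\kappa\,(w\cdot y^\tau-w\cdot c).
\]
The values of $w$ at the $\ell+1$ vertices of $\Sigma$ have average $w\cdot c$ and are at most $w\cdot y^\tau$. Two of them differ by $\|w\|_\infty=1$. So $w\cdot y^\tau-w\cdot c\ge1/(\ell+1)$, which gives $w\cdot(x-y)\ge\rho$.
\end{proof}

\section{Arbitrary Valuations}
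\label{a:general}

\begin{proof}[Proof of Theorem~\ref{t:general}]
For an outcome $\omega$, let $z_i(\omega)=(t(\omega))_{t\in T_i}$. Let $V_i\subseteq\R^{T_i}$ be the span of these vectors and $m_i\le k$ its dimension. By giving weight zero to the other buyers, the oracle approximately maximizes any linear function of $z_i(\omega)$. We use it to construct an approximate barycentric spanner, following Awerbuch and Kleinberg~\cite{AK}.

First we find a basis of $V_i$ among the vectors $z_i(\omega)$. Given a partial basis, call the oracle on each vector of a basis of its orthogonal complement, with both signs. If the partial basis does not yet span $V_i$, one of these problems has a positive optimum. The oracle then returns an outcome of positive value, whose vector extends the partial basis.

Next we improve the basis $z_i(\omega_{i1}),\ldots,z_i(\omega_{im_i})$. For each $j$, call the oracle on the $j$th coordinate function of this basis, extended linearly to $\R^{T_i}$, with both signs. If it returns an outcome whose $j$th coordinate exceeds $2$ in absolute value, replace $\omega_{ij}$ by that outcome and start again. Fix $m_i$ rows on which $V_i$ projects injectively. Each replacement more than doubles the absolute value of the determinant of the basis on these rows. This determinant is non-zero, and its entries are $b$-bit rationals, so there are at most $\poly(k,b)$ replacements. At termination, all coordinates of all vectors $z_i(\omega)$ are at most $2/\alpha\le H$ in absolute value.

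Let $y_i(\omega)\in[-H,H]^{m_i}$ be the coordinates of $z_i(\omega)$ in the final basis, and let $\F=\{(y_i(\omega))_i:\omega\in\Omega\}$. Represent $t\in T_i$ by the non-negative vector $(t(\omega_{ij}))_j$. Its inner product with $y_i(\omega)$ is $t(\omega)\ge0$. Excluding buyer $i$ sets $y_i$ to $0$ and leaves the other blocks unchanged, which gives (F1). Excluding everyone but $i$ from $\omega_{ij}$ gives a unit vector, so (F2) holds. A linear function of $y(\omega)$ is a virtual welfare objective, so (F3) holds. All new numbers have bit length $\poly(k,b)$.

Every allocation that our auction uses is an oracle answer, a unit vector or zero, possibly with some buyers excluded. We therefore know an outcome that realizes it. The change of coordinates preserves all values, and hence truthfulness and revenue, so Theorems~\ref{t:indep} and~\ref{t:hidden} apply.
\end{proof}

\end{document}
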